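\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\cut}{\backslash}

\title{Splitting links by a single crossing change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a non-split link in $S^3$ with at least two components. We give an algorithm that decides whether a single crossing change turns $L$ into a split link, a totally split link, or an unlink. When $L$ is prime there are only finitely many such crossing changes, and the algorithm lists them. Lackenby proved this for hyperbolic 2-string prime links, under a further hypothesis that excludes every two-component link that is split by a crossing change between its components.

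We regard a crossing change as a tangle replacement of distance two. The main step uses sutured manifolds to bound how often the replaced tangle meets an essential surface in any finite cover of the link exterior. By virtual specialness, this leaves finitely many homotopy classes for the twisting arc. A norm-minimizing surface containing the arc then leaves finitely many isotopy classes.
\end{abstract}

\section{Introduction}

Let $L$ be an oriented non-split link in $S^3$ with at least two components, and let $D$ be a disk that meets $L$ transversely in two points of opposite sign. We call $c=\partial D$ a \textit{twisting circle}, and an arc in $D$ joining the two points a \textit{twisting arc}. Surgery on $c$ with coefficient $\pm1$ turns $L$ into a link $L'\subset S^3$. This operation is a \textit{crossing change}, and switching a crossing in any diagram of $L$ is an instance of it. Two crossing changes are \textit{equivalent} if their coefficients agree and their twisting circles are isotopic in $S^3-L$. A crossing change is \textit{splitting} if $L'$ is a split link. It is \textit{mixed} if $D$ meets two different components of $L$.

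Several invariants count the crossing changes needed to pull a link apart. Adams \cite{Ad96} counts those needed to reach a split link. Batson and Seed \cite{BS15} count the mixed ones needed to reach a \textit{totally split} link, that is, a split union of knots. Both counts are called the \textit{splitting number}. The \textit{unlinking number} counts those needed to reach an unlink. Many lower bounds are known, for instance in \cite{BS15,CFP17}, but the minimum is taken over all diagrams, and even the first case of computing it is difficult.

\begin{ques}\label{mainques}
Is there an algorithm that decides whether a link has splitting number one?
\end{ques}

The best previous result that we know of is due to Lackenby \cite{La21}. He gave an algorithm, and proved that there are finitely many splitting crossing changes, under three hypotheses: $L$ is hyperbolic, $L$ is 2-string prime, and if $L$ has exactly two components then their linking number is zero. A mixed crossing change alters the linking number by one. The last hypothesis therefore excludes every two-component link whose splitting number, in the sense of \cite{BS15}, is one.

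Our starting point is an idea that Rogers \cite{Ro19} applied to cosmetic twists on fibered knots. He looks at a crossing change in two ways. As a surgery on $c$, it is subject to Gabai's theorem \cite{Ga87}, which places the twisting arc on a norm-minimizing surface, as in \cite{Ka12}. Through the Montesinos trick it is also a surgery of distance two, and such surgeries are much more rigid than integral ones. We use both views to answer Question \ref{mainques} in full.

\begin{thm}\label{mainthm1}
There is an algorithm that takes a diagram of a non-split link $L\subset S^3$ with at least two components, and decides whether one crossing change turns $L$ into:
\begin{itemize}
\item[(a)] a split link;
\item[(b)] a totally split link;
\item[(c)] an unlink.
\end{itemize}
The same holds if the crossing change is required to be mixed.
\end{thm}

\begin{thm}\label{mainthm2}
A prime non-split link in $S^3$ admits only finitely many splitting crossing changes up to equivalence. There is an algorithm that produces a finite list containing a representative of each.
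\end{thm}

The Montesinos trick is also the basis of \cite{La21}. However, when $L$ has two components with odd linking number, its branched double cover is a rational homology sphere. There is then no surface disjoint from the surgery curve with which to begin a sutured hierarchy. We therefore keep the distance-two point of view but work downstairs, on the Conway sphere around the crossing. No theorem from \cite{Ro19} or \cite{La21} is used.

The central step is Theorem \ref{corethm}. It concerns the curve $b$ on this Conway sphere that separates the two strands of $L'$. It says that an essential surface $Q$ in any finite cover of the exterior of $L$ can be isotoped to meet the preimage of $b$ at most $-6\chi(Q)$ times. For surfaces in the link exterior itself, results of this kind go back to Scharlemann and Thompson \cite{ST88} and Eudave-Mu\~noz \cite{EM88}, and the closest is an inequality of Taylor \cite{Ta14}. Passing to finite covers matters because a theorem of Wise \cite{Wi21} then supplies enough surfaces to bound the length of $b$. Our last step, a search for arcs on norm-minimizing surfaces, follows the strategy of Coward and Lackenby \cite{CL11}.

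\medskip\noindent\textit{Organization.}
Section 2 collects the background and, in Section 2.4, fixes notation for a splitting crossing change. Section 3 contains the sutured manifold argument. A reader willing to accept Lemmas \ref{pullback} and \ref{annuluslem} and Proposition \ref{goodprop} can pass from the definitions in Section 3.1 directly to Section 4, where the theorems are proved. We close with two questions.

\section{Preliminaries}

All 3-manifolds are compact and oriented, and all embedded surfaces are two-sided. We write $\eta(\cdot)$ for an open tubular neighborhood and $E(L)$ for the exterior of $L$. Dehn filling of $X$ along a slope $s$ is written $X(s)$. A properly embedded surface is \textit{essential} if it is incompressible and no component is a sphere, a disk, or boundary-parallel. As usual, $\chi_-(Q)$ is the sum of $\max(0,-\chi)$ over the components of $Q$.

\subsection{Sutured manifolds}

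We follow \cite{Ga83,Sc89}. The boundary of a \textit{sutured manifold} $N$ consists of some tori, the \textit{toral sutures}, and two subsurfaces $R_+(N)$ and $R_-(N)$ that meet along closed curves, the \textit{sutures}. Let $R(N)$ be the disjoint union of $R_+(N)$ and $R_-(N)$. We say that $N$ is \textit{taut} if it is irreducible and $R(N)$ is incompressible and norm-minimizing.

Let $S\subset N$ be an oriented, properly embedded surface. Assume that $\partial S$ is transverse to the sutures and meets each toral suture in coherently oriented essential curves. Cutting along $S$ gives a sutured manifold $N\cut S$, in which the \textit{positive side} of $S$ is added to $R_+$ and the \textit{negative side} to $R_-$. Along $\partial S\cap R_+(N)$, a new suture thus appears on the negative side of $S$ and none on the positive side. The reverse holds along $\partial S\cap R_-(N)$. Each annulus cut from a toral suture carries one new suture.

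Call $S$ \textit{admissible} if no component of $\partial S$ bounds a disk in $R(N)$ and no component of $S$ is a disk with boundary in $R(N)$. A \textit{product disk} is a disk that crosses the sutures twice. (Gabai also lets $\partial S$ run along a suture. Outside ball components, which we never need to decompose, such a curve can be pushed into $R(N)$ without changing $N\cut S$ or losing admissibility.)

\begin{thm}[Gabai \cite{Ga83,Ga87}; see also \cite{Sc89}]\label{sutthm}
\leavevmode
\begin{itemize}
\item[(a)] If $S$ is admissible and $N\cut S$ is taut, then $N$ is taut.
\item[(b)] If $S$ is a product disk and $N$ is taut, then $N\cut S$ is taut.
\item[(c)] A taut sutured manifold without closed components has a \textup{hierarchy}: a finite sequence of admissible decompositions, through taut sutured manifolds, that ends in a union of balls.
\item[(d)] Let $N$ be irreducible, with incompressible boundary consisting of toral sutures. Every nonzero class in $H^1(N;\mathbb Z)$ is dual to an admissible surface $F$ with $N\cut F$ taut. Any such $F$ is norm-minimizing.
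\end{itemize}
\end{thm}

The surface $R(N\cut S)$ is assembled from the two sides of $S$ and from pieces of $R(N)$, glued along the arcs and circles of $\partial S\cap R(N)$. When $S$ is admissible, no gluing circle bounds a disk piece, so every piece is $\pi_1$-injective in $R(N\cut S)$. If $N\cut S$ is also taut, it follows that $S$ and the components of $N\cut S$ are $\pi_1$-injective in $N$.

\subsection{Decompositions that avoid a torus}

\begin{thm}[Gabai]\label{gabthm}
Let $X$ be irreducible, with boundary consisting of at least two tori, and let $T$ be one of them. Let $F$ be a surface as in Theorem \ref{sutthm}(d) that is disjoint from $T$. Then there are taut sutured manifolds
\[N_1=X\cut F,\qquad N_{i+1}=N_i\cut S_i\quad(1\le i<n),\]
with each $S_i$ admissible and disjoint from $T$, such that $N_n$ is the union of a product sutured manifold and a component $Z$ with the following properties. The boundary of $Z$ consists of $T$ and a torus $T'$ carrying a nonempty family of parallel essential sutures. The inclusions of $T$ and $T'$ into $Z$ induce isomorphisms on $H_1(\,\cdot\,;\mathbb Q)$.
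\end{thm}

This is the sequence constructed in the proof of Theorem 1.8 of \cite{Ga87}; it is also written out in Section 2 of \cite{Ni09}. There an atoroidality hypothesis makes $Z$ a product $T\times I$. The general case follows as in Corollary 2.4 of \cite{Ga87}. By Haken finiteness there is a maximal rational homology product in $X-F$ between $T$ and another torus. One removes it, applies the atoroidal case, and puts it back.

\subsection{Hyperbolic manifolds and algorithms}

Let $J$ be a 3-manifold with nonempty boundary whose interior is hyperbolic of finite volume. A \textit{cord} is a nontrivial homotopy class of paths $(I,\partial I)\to(J,\partial J)$. Its length is the length of its geodesic representative between fixed disjoint cusp neighborhoods. Only finitely many cords have length below a given bound.

\begin{thm}[Wise \cite{Wi21}]\label{wisethm}
Some finite cover of $J$ has the fundamental group of a compact nonpositively curved cube complex whose hyperplanes are embedded and two-sided.
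\end{thm}

\begin{thm}[Thurston, Bonahon \cite{Bo86}]\label{bonthm}
A connected, nonseparating, essential surface in $J$ is either a fiber of a fibration over $S^1$ or has geometrically finite fundamental group.
\end{thm}

We also use the fact that the following tasks are algorithmic.
\begin{itemize}
\item[(A1)] Finding the split components and prime summands of a link, and recognizing the unknot \cite{Sch61,HLP99}.
\item[(A2)] Finding the JSJ decomposition of a link exterior and the exact hyperbolic structures on its hyperbolic pieces \cite{JT95,Ku19}. From such a structure one computes translation lengths and lists the cords below a given length.
\item[(A3)] Given $J$ and $m$, producing a finite list that contains, up to isotopy, every connected essential surface $F\subset J$ with $\chi_-(F)\le m$ \cite[Section 6.3]{Ma07}, and deciding which of these are fibers \cite{JT95}.
\item[(A4)] Deciding membership in a finitely generated subgroup of $\pi_1(J)$ \cite{FW16}.
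\end{itemize}

\subsection{Relating crossing changes to tangle replacement}

Fix a splitting crossing change from $L$ to $L'$, and let $B$ be a ball neighborhood of the disk $D$. We regard $L'$ as agreeing with $L$ outside $B$. The two strands of $L'\cap B$ are separated by a disk in $B$. Let $b\subset\partial B$ be the boundary of this disk. It divides $\partial B\cap E(L)$ into two pairs of pants $P_+$ and $P_-$.

With $b$ as the equator, $L'\cap B$ is a cap and a cup, while $L\cap B$ is a clasp of two hooks. The boundary of the disk separating the hooks meets $b$ in four points. In the branched double cover of $\partial B$, these two curves give slopes at distance two.

Let $W=B\cap E(L)$. This is a handlebody. Its fundamental group is free on meridians $x,y$ of the two hooks, joined to one another along the twisting arc, and $b$ represents the commutator $[x,y]$. We often thicken $b$ to an annulus. Then $\partial W$ consists of $P_\pm$ and three annuli, namely the one at $b$ and two \textit{hook annuli}. The next lemma is where distance two is needed. At distance one, $W$ would be a product and the lemma would fail.

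\begin{lem}\label{wlem}
The surfaces $P_\pm$ are incompressible in $W$. Suppose that a loop in $\partial W$ is null-homotopic in $W$ and consists of $k\ge1$ homotopically essential arcs in $P_+\cup P_-$, alternating with $k$ arcs that cross the three annuli. Then $k\ge3$.
\end{lem}
\begin{proof}
Gluing $P_+$ to $P_-$ turns $W$ into the exterior of the Whitehead link, which is hyperbolic. The image of $P_\pm$ is an incompressible thrice-punctured sphere, so it is totally geodesic \cite{Ad85}. Lift the loop to $\mathbb H^3$. Each essential arc joins two distinct parabolic points of a geodesic plane. Consecutive arcs lie in distinct disjoint planes that are tangent at a parabolic point. This rules out $k=1$. It also rules out $k=2$, since two disjoint planes have at most one point of tangency.
\end{proof}

Now let $J$ be either $E(L)$ or a piece of its JSJ decomposition that contains $W$. Put $M=\overline{J-W}$. The crossing change turns $J$ into a submanifold $J'$ of $E(L')$, obtained from $M$ by attaching a 2-handle along $b$.

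Since $J$ is irreducible, so is $M$. Meridians of $L$ are homologically nontrivial, so $P_\pm$ are incompressible in $M$ unless $b$ bounds a disk in $M$. Let $\varphi\in H^1(J;\mathbb Z)$ be the total linking number with $L$. It vanishes on $b$ and on $c$.

\begin{lem}\label{redlem}
There is a sphere in $J'$ with components of $\partial J'$ on both sides.
\end{lem}
\begin{proof}
As $J'\subset S^3$, it suffices to show that $J'$ is reducible. It has at least two boundary tori, so if it were irreducible its boundary would be incompressible. Gluing back the other JSJ pieces would then show that $E(L')$ is irreducible. But $L'$ is split.
\end{proof}

\section{Curves that cross the sutures twice}

The index used here is Scharlemann's \cite{Sc89}, and Lackenby \cite{La97} applied it to singular surfaces. Following an annulus through Gabai's sequence is a technique of Scharlemann and Thompson \cite{ST89} and of Kobayashi \cite{Ko89}. In their setting the slope of the annulus differs from the exceptional filling slope. We need the case in which the two agree.

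\subsection{An index inequality}

A \textit{singular surface} in a sutured manifold $N$ is a map $f\colon(Q,\partial Q)\to(N,\partial N)$, where $Q$ is compact and oriented and $f|_{\partial Q}$ is transverse to the sutures. Its \textit{index} is
\[I(Q)=\#\{\text{crossings of $\partial Q$ with the sutures}\}-2\chi(Q).\]
The index is even. A connected surface has negative index only if it is a sphere or a disk that misses the sutures. Let $I_+(Q)$ be the sum of $\max(0,I)$ over the components of $Q$.

Suppose that $Q$ is transverse to a decomposing surface $S$, and that on toral sutures $\partial Q$ never doubles back across $\partial S$. Cutting $Q$ along $S$ gives a singular surface $Q\cut S$ in $N\cut S$. Each arc of intersection raises $\chi$ by one and creates two crossings with sutures, so
\begin{equation}\label{additive}
I(Q\cut S)=I(Q).
\end{equation}

Now mark one suture $b$ of $N$. Call two crossings of $\partial Q$ with $b$ \textit{related} if some path in $Q$ between them is homotopic in $N$, rel endpoints, into $b$. This is an equivalence relation. Let
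\[\beta(Q)=\sum_{\text{classes}}\bigl|\text{sum of the signs of the crossings in the class}\bigr|.\]
Cutting $Q$ or $N$ away from $b$ refines the classes, so it does not decrease $\beta$.

\begin{defn}
A sutured manifold with a marked suture is \textit{stiff} if it is taut and $I_+(Q)\ge2\beta(Q)$ for every singular surface $Q$.
\end{defn}

\begin{lem}\label{pullback}
Let $S\subset N$ be admissible and disjoint from the marked suture. If $N\cut S$ is stiff, then so is $N$. If $S$ is a product disk, the converse also holds.
\end{lem}
\begin{proof}
Suppose that $N\cut S$ is stiff. Then $N$ is taut by Theorem \ref{sutthm}(a). If the inequality fails in $N$, choose a counterexample $f\colon Q\to N$, transverse to $S$, that minimizes first $|f^{-1}(\partial S)|$ and then the number of circles in $f^{-1}(S)$. We may take $Q$ connected. Since $\beta(Q)>0$, we have $I(Q)\ge0$. By minimality, $\partial Q$ does not double back on toral sutures.

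If every component of $Q\cut S$ had nonnegative index, then \eqref{additive} would give $I(Q)\ge2\beta(Q\cut S)\ge2\beta(Q)$. So some component is a disk whose boundary meets a side of $S$ and lies in, say, $R_+(N\cut S)$. This loop is null-homotopic in $R_+(N\cut S)$. The pieces of that surface are $\pi_1$-injective, so an outermost arc argument on a null-homotopy gives one of three cases.

\textit{The loop lies in $S$ and is null-homotopic there.} Map the disk into $S$ and push it off. This removes a circle of $f^{-1}(S)$ without changing $I$ or $\beta$.

\textit{An arc of $\partial Q$ in $R_+(N)$ is homotopic there, rel endpoints, into $\partial S$.} Push it across $\partial S$. This lowers $|f^{-1}(\partial S)|$ without changing $I$ or $\beta$.

\textit{An arc of $f^{-1}(S)$ is homotopic in $S$, rel endpoints, into $\partial S\cap R_+(N)$.} Homotope the arc into $R_+(N)$, cut $Q$ along it, and push the two copies off $S$. This lowers both $|f^{-1}(\partial S)|$ and $I$ by two. There are at most two components, each of even index at least $-2$, so $I_+$ does not increase. Also $\beta$ does not decrease.

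Each case contradicts minimality, so $N$ is stiff.

For the converse, let $S$ be a product disk. Then $N\cut S$ is taut by Theorem \ref{sutthm}(b). The boundary of a singular surface in $N\cut S$ can be slid off the two copies of $S$ without changing the index, which makes it a singular surface in $N$. The value of $\beta$ is unchanged, since the components of $N\cut S$ are $\pi_1$-injective in $N$.
\end{proof}

For the rest of this section, a \textit{curve} on a taut sutured manifold $N$ is a simple closed curve $a\subset\partial N$ that is homotopically nontrivial in $N$, transverse to the sutures, and disjoint from the toral sutures. A \textit{collar} of $a$ is an embedded annulus $A$ with $A\cap\partial N=a$, whose other boundary component is a knot $a'$ in the interior of $N$.

Remove $\eta(a')$ and regard the new boundary torus as a toral suture. The result is still taut, since $a'$ is homotopically nontrivial. Now decompose along $A$, with either orientation, and mark the suture that comes from $\partial\eta(a')$. The two resulting sutured manifolds $N_a^+$ and $N_a^-$ do not depend on the choice of collar.

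\begin{defn}
The curve $a$ is \textit{good} if at least one of $N_a^+$ and $N_a^-$ is stiff.
\end{defn}

\begin{lem}\label{baselem}
If $a$ misses the sutures, then both $N_a^+$ and $N_a^-$ are stiff.
\end{lem}
\begin{proof}
Here $N^\pm_a$ is $N$ with two new sutures parallel to $a$, namely the marked suture $b$ and another suture $b^*$. The surface $R(N_a^\pm)$ is incompressible because $a$ is nontrivial. It is norm-minimizing because a competitor, capped off with annuli near $b\cup b^*$, is a competitor for $R(N)$. So $N^\pm_a$ is taut.

Let $Q$ be a connected singular surface, and let $I_N(Q)$ be its index with respect to the sutures of $N$. Let $k$ be the number of arcs of $\partial Q$ that run across the annulus from $b$ to $b^*$. An arc in this annulus with both ends on $b$ joins related crossings of opposite sign. Hence $\beta(Q)\le k$, and
\[I(Q)\ge I_N(Q)+2k\ge I_N(Q)+2\beta(Q).\]
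We are done unless $Q$ is a sphere or a disk with boundary in $R(N)$. In the latter case $\partial Q$ is null-homotopic in $R(N)$. A null-homotopy transverse to $b$ sorts the crossings into related pairs of opposite sign, so $\beta(Q)=0$.
\end{proof}

\subsection{Changing the order of two decompositions}

In this subsection $N$ is taut, $S\subset N$ is admissible, and $N\cut S$ is taut. Let $A\subset N$ be properly embedded, and either a disk that meets the sutures or a $\pi_1$-injective annulus. Assume that no toral suture meets both $A$ and $S$. All isotopies preserve the sutures.

A \textit{$\partial$-compression} of $A$ is an embedded disk $\Delta$ bounded by an arc $\alpha=\Delta\cap A$ and an arc $\Delta\cap\partial N$ in the interior of $R(N)$. We require that $\alpha$ not cut off from $A$ a disk missing the sutures.

We say that $A$ is in \textit{normal position} if it is transverse to $S$ and:
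\begin{itemize}
\item no disk in $R(N)$ is bounded by an arc of $\partial A$ and an arc of $\partial S$;
\item every component of $A\cut S$ has nonnegative index.
\end{itemize}
The next lemma is a version of Lemma 7.5 of \cite{Sc89}.

\begin{lem}\label{normlem}
If $A$ has no $\partial$-compression, it can be isotoped into normal position.
\end{lem}
\begin{proof}
Minimize first $|\partial A\cap\partial S|$ and then the number of circles in $A\cap S$. The first condition then holds. Both surfaces are incompressible and $N$ is irreducible, so no circle of $A\cap S$ is trivial in either surface.

Suppose that a component of $A\cut S$ is a disk missing the sutures. Its boundary bounds a disk in $R(N\cut S)$. An outermost piece of the latter disk cannot lie in $R(N)$, by the first condition, so it lies in $S$. Passing to an outermost arc of $A\cap S$ in this piece, we obtain a disk $\Delta\subset S$ bounded by an arc $\alpha=\Delta\cap A$ and an arc in $R(N)$.

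As $\Delta$ is not a $\partial$-compression, $\alpha$ cuts off a disk $D_0\subset A$ missing the sutures. By tautness, $D_0\cup\Delta$ cobounds a ball with a disk in $R(N)$. The rest of $A$ lies outside this ball, because it meets the sutures or carries a nontrivial loop. Pushing $D_0$ through the ball and past $\Delta$ lowers $|\partial A\cap\partial S|$, a contradiction.
\end{proof}

\begin{lem}\label{swaplem}
Suppose that $A$ meets the sutures and is in normal position. Suppose also that it is oriented so that $N''=(N\cut S)\cut(A\cut S)$ is taut. Then some union $S^*$ of components of $S\cut A$ is admissible in $N\cut A$, and $(N\cut A)\cut S^*$ is $N''$ with some ball components deleted. In particular, $N\cut A$ is taut.
\end{lem}
\begin{proof}
Start with $S^*=S\cut A$, so that $(N\cut A)\cut S^*=N''$. No circle of $A\cap S$ is trivial in $A$, and hence none is trivial in $S$. So the components of $S^*$ are $\pi_1$-injective in $S$, and therefore in $N$.

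Suppose that a component of $\partial S^*$ bounds a disk $E$ in $R_+(N\cut A)$. We claim that $E$ lies on the negative side of $S^*$. The surface $R_+(N\cut A)$ consists of pieces of $R_+(N)$ and the positive side of $A$, glued along $\partial A\cap R_+(N)$. The disk $E$ contains no closed gluing curve, as these are nontrivial in $N$. It must meet a gluing arc, because $S$ is admissible and $A\cap S$ has no trivial circles. By normal position, an outermost piece $E_0$ of $E$ lies in $A$. It is bounded by an arc of $A\cap S$ and an arc in $R_+(N)$.

By the count that gives \eqref{additive}, the components of $A\cut S$ inside $E_0$ have total index $0$ if $E_0$ lies on the negative side of $S$. They have total index $-2$ otherwise, which normal position excludes. This proves the claim.

Take $E$ innermost. By the claim, $\partial E$ is a suture of $N''$ and $E$ is a component of $R_+(N'')$. Since $N''$ is taut, $E$ lies on a ball component with one suture. The component of $S^*$ containing $\partial E$ lies on this ball and is $\pi_1$-injective. So it is a disk parallel to $E$. Deleting it from $S^*$ changes $N''$ only by deleting the ball. We repeat this, and do the same for $R_-$, until no component of $\partial S^*$ bounds a disk in $R(N\cut A)$.

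It remains to show that the set $\mathcal D$ of disk components of $S^*$ with boundary in $R_+(N\cut A)$ is empty; the case of $R_-$ is the same. The negative side of a member of $\mathcal D$ is a component of $R_-(N'')$, so it lies on a ball component. The $R_+$ disk of this ball is not contained in $R_+(N\cut A)$, by the previous paragraph. It therefore contains the positive side of at least one component of $S^*$, and by $\pi_1$-injectivity every such component belongs to $\mathcal D$.

Each member of $\mathcal D$ has only one positive side. By counting, each of these balls therefore contains exactly one. If $\mathcal D$ is nonempty, the balls fit together cyclically to form a solid torus component of $N\cut A$ whose entire boundary lies in $R_+$. This is impossible: the components of $N\cut A$ adjacent to $A$ have sutures, and the others are components of the taut manifold $N$.

Thus $S^*$ is admissible, and Theorem \ref{sutthm}(a) shows that $N\cut A$ is taut.
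\end{proof}

\begin{lem}\label{complem}
Let $A_1$ be obtained by compressing $A$ along a $\partial$-compression $\Delta$. For one orientation of $A$, the disk $\Delta$ is a product disk in $N\cut A$, and $(N\cut A)\cut\Delta\cong N\cut A_1$.
\end{lem}
\begin{proof}
Say $\Delta\cap\partial N\subset R_+(N)$. Orient $A$ so that $\Delta$ lies on its negative side. Then $\Delta$ crosses the sutures of $N\cut A$ exactly at its two corners. On the negative side, passing from $A$ to $A_1$ cuts the manifold along $\Delta$. On the positive side it attaches $\Delta\times I$ along the disk $\alpha\times I\subset R_+$. The exposed boundary of $\Delta\times I$ lies in $R_+$, so this changes nothing.
\end{proof}

\subsection{Finding good curves}

\begin{lem}\label{squarelem}
Let $N$ be taut and let $A\subset N$ be a disk that crosses the sutures four times. Then $N\cut A$ is taut for some orientation of $A$.
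\end{lem}
\begin{proof}
We use induction on the length of a hierarchy for $N$. A $\partial$-compression turns $A$ into two product disks. If one exists, we are done by Lemma \ref{complem} and Theorem \ref{sutthm}. This covers the case of a ball. There $\partial A$ and the suture bound a bigon, which becomes a $\partial$-compression when it is extended slightly across the suture and pushed into $N$.

Otherwise, put $A$ in normal position with respect to the first surface $S$ of the hierarchy. Since $I(A)=2$, the surface $A\cut S$ consists of product disks and one disk that crosses the sutures four times. By induction and Theorem \ref{sutthm}(b), we can orient $A$ so that $(N\cut S)\cut(A\cut S)$ is taut. Now apply Lemma \ref{swaplem}.
\end{proof}

\begin{lem}\label{critlem}
Let $N$ be taut and let $a$ be a curve that crosses the sutures twice. Then $a$ is good in each of the following situations.
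\begin{itemize}
\item[(a)] Some collar of $a$ has a $\partial$-compression in $N-\eta(a')$.
\item[(b)] There is a properly embedded annulus $A$ from $a$ to a curve in $R(N)$, and $N\cut A$ is taut for some orientation of $A$.
\item[(c)] There are an admissible surface $S$ with $N\cut S$ taut and a collar $A$ of $a$ with $a'\cap S=\emptyset$, such that $A$ is in normal position, $A\cap S$ contains no circles, and the annular component of $A\cut S$ is a collar of a good curve $a_1$ on $N\cut S$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The compression produces a product disk $D_1$ and a collar of a curve $a_0$ that misses the sutures. Both manifolds $(N\cut D_1)^\pm_{a_0}$ are stiff by Lemma \ref{baselem}. Apply Lemmas \ref{complem} and \ref{pullback}.

(b) Let $a'$ be the core of $A$. It divides $A$ into a collar of $a$ and a second annulus $A'$. Let $N^+_a$ be formed using the given orientation. One boundary component of $A'$ runs along the marked suture of $N_a^+$. Slide it onto the positive side of the collar. Then $A'$ is admissible and disjoint from the marked suture. The manifold $N_a^+\cut A'$ is $N\cut A$ with two new parallel sutures on the negative side of $A$, one of which is marked. It is stiff by Lemma \ref{baselem}, so $N_a^+$ is stiff by Lemma \ref{pullback}.

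(c) Let $\mathcal D$ be the union of the disk components of $A\cut S$. The total index of $A\cut S$ is two. If $a_1$ crosses the sutures, then $\mathcal D$ consists of product disks. Orient $A$ so that $(N\cut S)^\pm_{a_1}$ is stiff. By Lemma \ref{pullback}, it stays stiff when we decompose along $\mathcal D$.

If $a_1$ misses the sutures, then $\mathcal D$ consists of product disks and one disk that crosses the sutures four times. By Lemma \ref{squarelem}, we can orient $A$ so that $(N\cut S)\cut\mathcal D$ is taut. Then $((N\cut S)\cut\mathcal D)^\pm_{a_1}$ is stiff by Lemma \ref{baselem}.

In both cases, decomposing $N-\eta(a')$ along $S$ and then along $A\cut S$ gives a stiff manifold. Its marked suture is homotopically nontrivial, so it does not lie on a ball. Lemma \ref{swaplem}, applied in $N-\eta(a')$, and Lemma \ref{pullback} now show that $a$ is good.
\end{proof}

\begin{lem}\label{annuluslem}
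Let $N$ be taut and let $a$ be a curve that crosses the sutures at most twice. If there is a properly embedded annulus $A$ from $a$ to a curve in $R(N)$, then $a$ is good.
\end{lem}
\begin{proof}
We use induction on the length of a hierarchy; balls carry no curves. By Lemma \ref{baselem}, we may assume that $a$ crosses the sutures twice.

Suppose that $A$ has a $\partial$-compression along an arc $\alpha$. If $\alpha$ joins the two boundary components, the compression gives a product disk. Lemma \ref{complem} then shows that $N\cut A$ is taut for some orientation, and Lemma \ref{critlem}(b) applies. If not, both ends of $\alpha$ lie on $a$, and Lemma \ref{critlem}(a) applies to a subannulus of $A$.

If $A$ has no $\partial$-compression, put it in normal position with respect to the first surface $S$ of the hierarchy. Suppose that some arc of $A\cap S$ joins the two boundary components of $A$. Then $A\cut S$ consists of product disks and one disk that crosses the sutures four times. By Lemmas \ref{squarelem} and \ref{swaplem}, we are again in the situation of Lemma \ref{critlem}(b).

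Finally, suppose that there is no such arc. Let $A_1$ be the annular component of $A\cut S$ nearest to $a$, and let $a_1$ be its boundary component on the side of $a$. Since $I(A_1)\le2$, either $a_1$ misses the sutures, or it crosses them twice and the other boundary component misses them. So $a_1$ is good, by Lemma \ref{baselem} or by induction. Apply Lemma \ref{critlem}(c) to the part of $A$ between $a$ and the core of $A_1$.
\end{proof}

\begin{propn}\label{goodprop}
Let $X$, $T$ and $F$ be as in Theorem \ref{gabthm}. Let $\sigma$ and $\mu$ be slopes on $T$ that intersect once. Suppose that:
\begin{itemize}
\item $X(\sigma)$ is reducible and embeds in $S^1\times S^2$;
\item $N_1=X\cut F$ contains a properly embedded annulus $A_1$ from $\sigma$ to a curve $a_1$ that crosses the sutures at most twice.
\end{itemize}
Then $N_1(\mu)$ is taut, and $a_1$ is a good curve on it.
\end{propn}
\begin{proof}
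Take the sequence $N_1,\dots,N_n$ from Theorem \ref{gabthm}. We first construct annuli $A_i\subset N_i$ from $\sigma$ to curves $a_i$ that cross the sutures at most twice. Given $A_i$, compress it if it has a $\partial$-compression, and keep the annular component. That component misses the sutures, so it has no further $\partial$-compression. Then put the annulus in normal position with respect to $S_i$, and let $A_{i+1}$ be the piece that meets $T$. By \eqref{additive}, $I(A_{i+1})\le2$.

The curve $a_n$ is essential on the torus $T'\subset\partial Z$. We claim that it is isotopic on $T'$ to the sutures. It bounds a disk in $Z(\sigma)$, so $Z(\sigma)$ is the connected sum of a solid torus with meridian $a_n$ and a closed manifold $Y$. Since $b_1(Z(\sigma))=1$, the manifold $Y$ is a rational homology sphere. Since $Z(\sigma)$ embeds in $S^1\times S^2$, it follows that $Y=S^3$.

If the claim were false, the sutures would be two longitudes of this solid torus, and $N_n(\sigma)$ would be taut. Repeated use of Theorem \ref{sutthm}(a) would make $X(\sigma)$ taut, and in particular irreducible. This proves the claim.

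The manifold $Z(\mu)$ is homeomorphic to $Z$ cut along $A_n$, so it is irreducible. Its sutures are parallel to the core of $A_n$, which is homotopically nontrivial. Hence $Z(\mu)$ is taut. By Theorem \ref{sutthm}(a), every $N_i(\mu)$ is taut. By $\pi_1$-injectivity, $a_i$ is homotopically nontrivial in $N_i(\mu)$. Extending $A_i$ to the core of the filling solid torus makes it a collar of $a_i$.

We now show by descending induction that $a_i$ is good in $N_i(\mu)$. If $a_i$ misses the sutures, use Lemma \ref{baselem}. If $A_i$ has a $\partial$-compression, use Lemma \ref{critlem}(a). These cases include $i=n$. Indeed, if $a_n$ meets the sutures, then by the claim it forms a bigon with one of them, and this gives a $\partial$-compression as in Lemma \ref{squarelem}.

In the remaining case, $A_i$ itself was put in normal position with respect to $S_i$. Let $A$ be the annular component of $A_i\cut S_i$ nearest to $a_i$, and let $a$ be its boundary component on the side of $a_i$. If $A=A_{i+1}$, then $a=a_{i+1}$ is good by induction. Otherwise the other boundary component of $A$ is a circle on $S_i$, and $a$ is good by Lemma \ref{annuluslem}. In either case, Lemma \ref{critlem}(c) applies to the part of $A_i$ between $a_i$ and the core of $A$.
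\end{proof}

\section{Proof of Theorems \ref{mainthm1} and \ref{mainthm2}}

We return to a splitting crossing change, with the notation of Section 2.4.

\subsection{Essential surfaces in finite covers}

The boundary of $M$ contains two \textit{string annuli}, around the two arcs of $L$ that leave $B$. We make $M$ a sutured manifold with marked suture $b$ and with $P_\pm\subset R_\pm(M)$. If the crossing change is mixed, one string annulus has both ends on $P_+$ and the other has both ends on $P_-$. We add them to $R_+$ and $R_-$ respectively. If it is not mixed, both string annuli run from $P_+$ to $P_-$, and we take their cores as sutures. All other boundary components are toral sutures.

\begin{lem}\label{stifflem}
If $b$ does not bound a disk in $M$, then $M$ is stiff.
\end{lem}
\begin{proof}
Thicken $b$ to an annulus. Glue $P_+$ to $P_-$ by an orientation-reversing homeomorphism that matches their copies of $b$ and preserves the restriction of $\varphi$. Call the result $X$. Let $P\subset X$ be the image of $P_\pm$, let $T$ be the boundary torus formed by the annulus at $b$, and put $\sigma=P\cap T$.

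The surface $P$ is incompressible and $X$ is irreducible. The gluing can be realized in $S^3$ by replacing the clasp with a two-strand braid and removing $\eta(b)$. Then $\sigma$ is the longitude of the unknot $b$, so $X(\sigma)$ embeds in $S^1\times S^2$. Also, $X(\sigma)$ is obtained from $J'$ by identifying two annuli in its boundary. The sphere from Lemma \ref{redlem} therefore shows that $X(\sigma)$ is reducible.

The class $\varphi|_M$ extends over $X$. By adding a multiple of the class dual to $P$, we make the extension vanish on $T$. Let $F$ be a dual surface given by Theorem \ref{sutthm}(d). It is disjoint from $T$, and we may assume that it meets each of the two meridional boundary components of $P$ once. After removing trivial circles, $F\cap P$ consists of an arc $\delta$ and circles parallel to $\sigma$.

Cutting $P$ along $\delta$ gives an annulus from $\sigma$ to a curve $a$ on $N_1=X\cut F$ that crosses the sutures twice. Apply Proposition \ref{goodprop} to the component of $P\cut F$ that meets $T$. We find that $N_1(\mu)$ is taut. If $F\cap P$ has no circles, the proposition also says that $a$ is good. If there are circles, then $a$ is still homotopically nontrivial in $N_1(\mu)$, since it is homotopic to $\sigma$ in $X(\mu)$. It is joined to the nearest circle by an annulus, so it is good by Lemma \ref{annuluslem}.

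In $X(\mu)$, slide the core of the filling along $P$ past all the circles. This does not change the homeomorphism type of $(X,P)$, so we may assume that $F\cap P=\delta$. Now $P\cut F$ is a collar of $a$. Let $F_0\subset M$ be $F$ cut along $\delta$. Cutting along $F$ and $P$ in the two possible orders gives
\[M\cut F_0\cong N_1(\mu)^\pm_a .\]
The sutures agree on the square left from each string annulus, where on both sides there is a single arc separating the edges adjacent to $R_+$ from those adjacent to $R_-$. Changing the sign interchanges $R_+(M)$ and $R_-(M)$, which does not affect stiffness. So we may assume that $M\cut F_0$ is stiff.

It remains to check that $F_0$ is admissible. A component of $\partial F_0$ lies in $R(M)$ only in the mixed case. It is then a nonseparating curve in the punctured torus $R_\pm(M)$. If it bounded a disk in $M$, so would $b$. Thus $F_0$ is admissible, and Lemma \ref{pullback} completes the proof.
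\end{proof}

\begin{thm}\label{corethm}
Suppose that $b$ does not bound a disk in $M$. Let $Q$ be an essential surface in a finite cover $\widehat J$ of $J$.
\begin{itemize}
\item[(a)] $Q$ can be isotoped to meet the preimage of $b$ in at most $-6\chi(Q)$ points.
\item[(b)] If $\widehat J=J$ and $\chi(Q)=0$, then every component of $\partial Q$ on a torus that meets $B$ is a meridian of $L$.
\end{itemize}
\end{thm}
\begin{proof}
We use hats for preimages in $\widehat J$. Isotope $Q$ to minimize $n=|Q\cap\widehat b|$, and let $Q^\circ=Q-\eta(\widehat b)$. The manifold $\widehat J-\eta(\widehat b)$ is irreducible, since it is a union of irreducible pieces along the incompressible surface $\widehat P_+\cup\widehat P_-$.

By minimality $Q^\circ$ is incompressible, and it has no disk or boundary-parallel components. As the ambient boundary consists of tori, $Q^\circ$ is also boundary-incompressible. In particular, no path in $Q^\circ$ between different boundary components is homotopic into the boundary. Isotope $Q^\circ$ so that its boundary meets $\partial\widehat P_\pm$ minimally, and so that all arcs and circles of intersection with $\widehat P_\pm$ are essential in both surfaces.

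Cut $Q^\circ$ along $\widehat P_\pm$ into $Q_M\subset\widehat M$ and $Q_W\subset\widehat W$. Call an arc of $\partial Q^\circ$ between consecutive points of $\partial\widehat P_\pm$ a \textit{corner}. For a union $Q'$ of pieces, let $I'(Q')$ be its number of corners minus $2\chi(Q')$. Each arc of intersection raises $\chi$ by one and creates two corners, so
\begin{equation}\label{total}
I'(Q_M)+I'(Q_W)=-2\chi(Q^\circ)=-2\chi(Q)+2n .
\end{equation}
Every disk piece has at least two corners, so every piece has $I'\ge0$.

Project $Q_M$ to a singular surface in $M$. Each of the $n$ new boundary components of $Q^\circ$ contributes one crossing with the suture $b$. No two of these crossings are related, as otherwise a path between different boundary components of $Q^\circ$ would be homotopic into the boundary. Hence $\beta(Q_M)=n$. Every crossing with a suture is a corner, so Lemma \ref{stifflem} gives
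\[I'(Q_M)\ge I_+(Q_M)\ge2n .\]

The surface $Q_W$ has $n$ corners at $\widehat b$ and some number $h$ of corners on the hook annuli. A component with $k$ corners has $I'\ge k$ if it is not a disk. If it is a disk, then $k\ge3$ by Lemma \ref{wlem}, so $I'=k-2\ge k/3$. Hence $I'(Q_W)\ge(n+h)/3$.

Substituting into \eqref{total} gives
\[n+h\le-6\chi(Q),\]
which proves (a). If $\chi(Q)=0$, then $h=0$. A non-meridional curve on a torus that meets $B$ must cross a hook annulus, so (b) follows.
\end{proof}

\subsection{Reduction to a hyperbolic piece}

\begin{lem}\label{primelem}
Every splitting crossing change on $L$ takes place within one prime summand $L_0$ of $L$, and is a splitting crossing change on $L_0$.
\end{lem}
\begin{proof}
Take $J=E(L)$. Suppose first that $b$ bounds a disk in $M$. Two parallel copies of this disk, together with the two hemispheres of $\partial B$, form two spheres that each meet $L$ twice. They exhibit $L$ as a connected sum in which the clasp lies in a Hopf link summand, and we are done.

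Otherwise, suppose that $L$ is composite. Let $A\subset E(L)$ be the essential meridional annulus of a decomposing sphere. By Theorem \ref{corethm}, we may assume that $A$ misses $b$ and meets $P_\pm$ in circles that are essential in both surfaces. These circles are cores of $A$, so $\varphi$ is $\pm1$ on them. They are therefore parallel in $P_\pm$ to meridians of $L$.

Surger $A$ along an outermost annulus that such a circle cuts from $P_\pm$. This gives two meridional annuli, at least one of which is again essential. Repeating the step, we obtain a decomposing sphere disjoint from $\partial B$. It lies outside $B$, since the clasp has no local knots.

Thus $L=L_1\#L_2$ and $L'=L_1'\#L_2$. A connected sum of non-split links is non-split, so $L_1'$ is split. The lemma follows by induction on the number of prime summands.
\end{proof}

\begin{lem}\label{hyplem}
Let $L$ be prime and not a Hopf link. After an isotopy, $W$ lies in a hyperbolic piece $J$ of the JSJ decomposition of $E(L)$, and $b$ does not bound a disk in $M$.
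\end{lem}
\begin{proof}
The statement about $b$ follows from the first paragraph of the previous proof. Apply Theorem \ref{corethm} in $E(L)$ to the JSJ tori. We may assume that they miss $b$ and meet $P_\pm$ in essential circles.

Suppose that one of these circles is meridional. An outermost one lets us surger its torus to a meridional annulus, which is boundary-parallel because $L$ is prime. The torus is then compressible or boundary-parallel, a contradiction.

So all the circles are parallel to $b$, and the tori meet the handlebody $W$ in incompressible annuli. The two boundary curves of such an annulus cobound an annulus in $\partial B\cap W$, and the two annuli together bound a solid torus in $W$. Since $[x,y]$ is not a proper power, this solid torus is a product region between them. We can therefore push the tori out of $W$, so that $W$ lies in a single piece $J$.

Suppose that $J$ is Seifert fibered. It is neither a solid torus nor $T^2\times I$, because $L$ is non-split and is not a Hopf link. So it contains an essential vertical annulus with both ends on a torus that meets $B$. This annulus is essential in $E(L)$, and it is meridional by Theorem \ref{corethm}(b). This contradicts the primeness of $L$. By geometrization, $J$ is hyperbolic.
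\end{proof}

\subsection{Locating the twisting arc}

The next lemma is essentially due to Scharlemann and Thompson \cite{ST89}. We include a proof because we need it inside a JSJ piece.

\begin{lem}\label{arclem}
There is an incompressible, norm-minimizing surface in $J$, dual to $\varphi$ and disjoint from $c$, that meets each meridian of $L$ in $\partial J$ once. One of its components $F$ contains the twisting arc $\gamma$ as an essential arc. The isotopy class of $c$ is determined by the pair $(F,\gamma)$.
\end{lem}
\begin{proof}
Let $X=J-\eta(c)$ and $T=\partial\eta(c)$. If $X$ were reducible, then $c$ would lie in a ball in $J$. Being unknotted in $S^3$, it would bound a disk in that ball, and $L'$ would be isotopic to $L$. So $X$ is irreducible.

The class $\varphi$ vanishes on $T$. Take a dual surface as in Theorem \ref{sutthm}(d), with a single boundary component on each torus that comes from $L$, and apply Theorem \ref{gabthm}. Let $s$ and $s'$ be the slopes with $X(s)=J$ and $X(s')=J'$.

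Both $Z(s)$ and $Z(s')$ are submanifolds of $S^3$ bounded by a torus, so both are irreducible. Each is therefore taut unless its sutures bound disks. That can happen only when the filling slope is proportional to the sutures in $H_1(Z;\mathbb Q)$, and so for at most one slope.

By Lemma \ref{redlem} and Theorem \ref{sutthm}(a), $Z(s')$ is not taut. Hence $Z(s)$ is taut. By Theorem \ref{sutthm}(a) and (d), our surface is incompressible and norm-minimizing in $J$.

The surface meets $D$ in circles and one arc $\gamma$, which is a twisting arc. Within $D$, the curve $c$ is isotopic to the boundary of a thin disk that crosses $F$ along $\gamma$. This proves the last statement. If $\gamma$ were inessential in $F$, then $c$ would bound a disk in $J$, which we have excluded.
\end{proof}

From now on $J$ is a hyperbolic JSJ piece of $E(L)$. Since $F$ is essential and $\gamma$ is essential in $F$, the arc $\gamma$ represents a cord.

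\begin{propn}\label{cordprop}
One can compute a finite set of cords in $J$ that contains the twisting arc of every splitting crossing change for which $W\subset J$ and $b$ does not bound a disk in $M$.
\end{propn}
\begin{proof}
Enumerate finite covers $\widehat J$, cube complexes $C$ as in Theorem \ref{wisethm}, and isomorphisms $\pi_1(\widehat J)\cong\pi_1(C)$. By that theorem the search terminates. Realize the isomorphism by a piecewise linear map $\widehat J\to C$ transverse to the hyperplanes $H_1,\dots,H_r$. Let $Q_k^0$ be the preimage of $H_k$.

The lifts of $H_k$ to the universal cover of $C$ are dual to a tree on which $\pi_1(C)$ acts without inversions. Let $\ell_k(g)$ be the translation length of $g$ on this tree. The surface $Q_k^0$ is dual to the action. By compressing it and discarding trivial components, we obtain an essential, possibly empty, dual surface $Q_k$ with $\chi_-(Q_k)\le\chi_-(Q^0_k)$; see \cite{CS83}. Any loop in the conjugacy class of $g$ meets $Q_k$ at least $\ell_k(g)$ times.

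By Haglund \cite{Ha23}, every nontrivial $g$ has a combinatorial axis. Its conjugacy class is therefore represented by an edge loop in $C$ of length $\sum_k\ell_k(g)$. Put
\[m=6\sum_{k=1}^r\chi_-(Q^0_k).\]
This number is computable and does not depend on the crossing change.

Apply Theorem \ref{corethm} to each $Q_k$. It shows that a component of the preimage of $b$ in $\widehat J$ is represented by an edge loop of length at most $m$. So a positive power of $b$ is conjugate to one of finitely many computable elements of $\pi_1(J)$. This gives a computable upper bound for the translation length of $b$ in $\mathbb H^3$, and hence for the absolute value of its trace.

Recall that $b=[x,y]$, where $x$ and $y$ are the meridians at the two ends of a lift of $\gamma$. They are parabolic with distinct fixed points. After conjugation,
\[x=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad y=\begin{pmatrix}1&0\\z&1\end{pmatrix},\qquad \operatorname{tr}[x,y]=2+z^2 .\]
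Let $u$ and $v$ be the lengths of these two meridians on the boundaries of the fixed cusp neighborhoods. The corresponding horoballs have height $1/u$ and diameter $v/|z|$, so the cord $\gamma$ has length $\log(|z|/uv)$. This length thus has a computable upper bound, and (A2) produces the required set.
\end{proof}

\begin{propn}\label{isoprop}
Fix a cord in $J$ and a connected essential surface $F\subset J$. Suppose that $F$ meets each torus containing an end of the cord in a single curve, which crosses the meridian once. Up to isotopies of the pair $(F,\gamma)$ in $J$, only finitely many embedded arcs $\gamma\subset F$ represent the cord. One can compute a finite list of representatives.
\end{propn}
\begin{proof}
Lift the cord to $\mathbb H^3$. Let $\xi$ and $\zeta$ be its endpoints, and let $x$ and $y$ be the meridians that fix them. Say that a lift of $F$ \textit{reaches} a parabolic point if it has a boundary line on the corresponding horosphere.

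The lifts that reach $\xi$ form a sequence $F_k=x^kF_0$, $k\in\mathbb Z$. They are distinct, because $x$ has algebraic intersection number $\pm1$ with $F$. In particular, each has just one boundary line at $\xi$. The same holds at $\zeta$. So every homotopy class of arcs in $F$ that represents the cord comes from an integer $k$ for which $F_k$ reaches $\zeta$, and each such $k$ gives one class.

If $F$ is a fiber, these classes are the images of a single class under powers of the monodromy. The suspension flow then shows that the corresponding pairs $(F,\gamma)$ are isotopic, and it is enough to take $k=0$.

If $F$ is not a fiber, it is geometrically finite by Theorem \ref{bonthm}. Place $\xi$ at infinity. The rest of the limit set of $F_0$ lies in a strip of finite width, and $x$ translates across this strip. So only finitely many $F_k$ reach $\zeta$.

To find them, choose $g\in\pi_1(J)$ such that $gF_0$ reaches $\zeta$. Then $F_k$ reaches $\zeta$ if and only if $x^{-k}y^lg$ stabilizes $F_0$, where $l$ is the unique integer for which this element has algebraic intersection number zero with $F$. By (A4), this can be decided for each $k$.

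In the tree dual to the lifts of $F$, the lifts that reach $\xi$ are the edges of the axis of $x$, and those that reach $\zeta$ are the edges of the axis of $y$. So the integers we seek form an interval. If it is nonempty, it contains an integer with $|k|\le d$, where $d$ is the distance in the tree between the midpoints of $F_0$ and $gF_0$. The distance $d$ is at most the number of times a loop representing $g$ meets $F$, plus one. Test this range of $k$. If a solution is found, continue in both directions until the test fails.

Finally, a homotopy class of arcs in $F$ contains at most one isotopy class of embedded arcs. One can decide whether it contains one, and if so construct it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Suppose that $L$ is a Hopf link. By Lemma \ref{arclem}, the twisting arc is the unique essential arc in the fiber annulus, so there is only one twisting circle to consider.

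Otherwise, compute the hyperbolic JSJ pieces of $E(L)$. By Lemma \ref{hyplem}, each splitting crossing change takes place in one of them. For each such piece $J$, construct any surface dual to $\varphi$. Its value of $\chi_-$ bounds that of the surface $F$ in Lemma \ref{arclem}, so (A3) gives a finite list of candidates for $F$.

Proposition \ref{cordprop} gives a finite list of cords, and Proposition \ref{isoprop} then gives a finite list of candidates for the pair $(F,\gamma)$. By Lemma \ref{arclem}, we obtain a finite list of curves that contains every splitting twisting circle up to isotopy. Discard those whose disks meet $L$ in two points of the same sign. For each remaining curve and each coefficient $\pm1$, construct $L'$, and use (A1) to keep the crossing change exactly when $L'$ is split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
Find the prime summands of $L$ using (A1). For each summand $L_0$ with at least two components, list its splitting crossing changes using Theorem \ref{mainthm2}. Each of these induces a splitting crossing change on $L$, since the other summands can be attached in small balls away from $B$. By Lemma \ref{primelem}, every splitting crossing change on $L$ takes place in some $L_0$ and is equivalent there to one on the list. It is mixed for $L$ exactly when it is mixed for $L_0$.

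The link $L'$ is obtained from $L_0'$ by attaching the other summands. Hence:
\begin{itemize}
\item $L'$ is totally split if and only if $L_0'$ is totally split and all the other summands are knots;
\item $L'$ is an unlink if and only if $L_0'$ is an unlink and there are no other summands.
\end{itemize}
These conditions are decidable by (A1). So each question in the theorem reduces to a finite number of tests.
\end{proof}

\subsection{Questions}

Our algorithm searches for a cubulated finite cover, and we have no estimate for its running time or for the length of the list it produces. Under his hypotheses, Lackenby \cite{La21} bounds the number of splitting crossing changes exponentially in the size of a triangulation of $E(L)$.

\begin{ques}
Does such a bound hold for all prime links? Is the problem of deciding whether a link has splitting number one in NP?
\end{ques}

The method stops at distance two. For a band surgery, Lemma \ref{wlem} fails and equation \eqref{total} gives no bound on $n$.

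\begin{ques}
Is there an algorithm that decides whether one coherent band surgery turns a given knot into a split link?
\end{ques}

\end{document}
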